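# Edmonds' problem for coefficient matrices of bounded rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Edmonds asked in 1967 for an efficient algorithm that computes the rank of a matrix $L_0+x_1L_1+\dots+x_mL_m$, where the $x_e$ are indeterminates. Deterministic polynomial-time algorithms are known when $L_1,\dots,L_m$ have rank one, and for skew-symmetric matrices when they have rank two. These two cases correspond to linear matroid intersection and linear matroid parity. We show that the problem is solvable in deterministic polynomial time whenever the ranks of $L_1,\dots,L_m$ are bounded by a constant. The algorithm is a local search. Its analysis rests on the fact that, as in graphical condensation, many-point quantities are determined by two-point ones. We deduce that generic rigidity of graphs of bounded degree can be decided in polynomial time in every fixed dimension. We also show that Birkhoff–von Neumann graphs can be recognized in deterministic polynomial time.

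## 1. Introduction

In [11] Edmonds posed the problem of computing the rank, over the field $F(x_1,\dots,x_m)$, of
$$
L(x)=L_0+x_1L_1+\dots+x_mL_m, \tag{1.1}
$$
where the $L_e$ are given matrices over a field $F$. Substituting random values solves it with high probability. A deterministic polynomial-time solution of the general problem would imply new circuit lower bounds [22].

A natural restriction is
$$
\operatorname{rank}L_e\le r\qquad(1\le e\le m), \tag{1.2}
$$
with $L_0$ arbitrary. The case $r=1$ is solved by work of Lovász [24], Geelen [13], and Ivanyos, Karpinski and Saxena [19]. For $r=2$ there are algorithms for skew-symmetric matrices [24, 14], and for matrices made of $2\times2$ blocks, each multiplied by its own variable [16]. The noncommutative rank is always computable in polynomial time [12, 20], but it can exceed the rank already for $r=2$. To our knowledge no deterministic polynomial-time algorithm was known for $r=2$, even when each variable occurs in only two entries.

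We give such an algorithm for every fixed $r$ (Theorem 3.1). The degree of the polynomial depends on $r$, and the proof gives no practical bound on it.

Our analysis has a parallel in Ciucu's generalization [10, Theorem 2.1] of Kuo's graphical condensation [23]. Let $\mathrm M(G)$ be the weighted number of perfect matchings of a graph $G$. If $G$ is planar and $u_1,\dots,u_{2k}$ lie in this order on a face, then
$$
\frac{\mathrm M(G\setminus\{u_1,\dots,u_{2k}\})}{\mathrm M(G)}
=\operatorname{Pf}\left[\frac{\mathrm M(G\setminus\{u_i,u_j\})}{\mathrm M(G)}\right]_{1\le i<j\le 2k}. \tag{1.3}
$$
Thus the exponentially many ways of modifying the graph at the marked places are governed by one array indexed by pairs. Under (1.2) a matrix has the same property, by a classical formula for the inverse. We use this twice. Since the array is small, the higher derivatives of a function of the inverse satisfy many relations. Since it is indexed by pairs, the relations among its entries obey a finiteness theorem. Together these facts show that a suitable local search cannot get stuck.

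Several ingredients have precedents. Local search on the values of the variables goes back to Geelen [13], and Bläser, Jindal and Pandey [7] used it to approximate the rank of (1.1). Shifting to a point where auxiliary polynomials are nonzero, so as to obtain a monomial with few variables, is the method of [26, 1] for bounded-read formulas. A random shift is used in [2] to determine a read-once determinant from small principal minors. Hrubeš and Joglekar [18] counted parameters to prove lower bounds for bounded-read determinants.

Section 2 contains the general result, and Section 3 applies it to Edmonds' problem and to rigidity. In Section 4 we combine it with the superposition argument of [23, 10] to recognize Birkhoff–von Neumann graphs, which answers the complexity question in [8, Problem 1.2].

## 2. The general identity test

Throughout, $F$ is $\mathbb Q$ or a finite field, and $r\ge1$ is fixed. We will need polynomially many distinct field elements. If $F$ is too small, we replace it by an extension of polynomial size, found by exhaustive search. This changes neither ranks nor identities.

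Let
$$
A(x)=A_0+x_1A_1+\dots+x_mA_m
$$
be an $n\times n$ matrix with $\det A\neq0$ and $\operatorname{rank}A_e\le r$ for $e\in[m]=\{1,\dots,m\}$. Denote by $\mathcal P_d$ the set of rational functions that can be written as a polynomial over $F$, of total degree at most $d$, in the $x_e$ and the entries of $A(x)^{-1}$.

**Theorem 2.1.** *For fixed $r$ and $d$ there is a deterministic polynomial-time algorithm for the following task. Given $A(x)$ and one point at which it is invertible, produce a list of points at which it is invertible, such that every nonzero $g\in\mathcal P_d$ is nonzero at some point of the list.*

The proof needs some notation and two auxiliary results.

Every minor of $A$ has degree at most $r$ in each variable. Hence for $g\in\mathcal P_d$,
$$
g\cdot(\det A)^d\ \text{ is a polynomial of degree at most } d(r+1)\text{ in each variable.} \tag{2.1}
$$

An *array* on a finite ordered set $E$ is a family $b=(b_{ef})_{e,f\in E}$ of $r\times r$ matrices over a field. For $J\subseteq E$, let $b_J$ be the block matrix $(b_{ef})_{e,f\in J}$. Factor $A_e=U_eV_e$, where $U_e$ is $n\times r$ and $V_e$ is $r\times n$. The role of the two-point ratios in (1.3) will be played by the array
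$$
B_{ef}(x)=V_e\,A(x)^{-1}U_f\qquad(e,f\in[m]).
$$

Let $R_k$ be the ring of integer polynomials in the variables $X_{ij}^{pq}$, where $i,j\in[k]$ and $p,q\in[r]$. A *test* is a pair $(J,h)$ with $J\subseteq E$ and $h\in R_{|J|}$. We allow $J$ to be empty. The value of the test on $b$ is $h(b_J)$. Its *complexity* is the largest of $|J|$, the degree of $h$, and the absolute values of the coefficients of $h$. The test *lies in* $K$ if $J\subseteq K$, and we then regard it as an integer polynomial in the entries of an array on $K$.

For the array $B(x)$ we identify a test with the function $h(B_J(x))$. A test of complexity at most $c$ belongs to $\mathcal P_c$. For fixed $c$ there are $O(m^c)$ such tests.

Let $a$ be a point at which $A$ is invertible, and put $x=a+y$. Each $g\in\mathcal P_d$ expands as a series in $F[[y_1,\dots,y_m]]$. Order the exponent vectors by total degree, and break ties lexicographically. This is a well-ordering compatible with addition. For $S\subseteq[m]$, let $v_S(g)$ be the least exponent that occurs in $g$ after setting $y_e=0$ for all $e\notin S$. If nothing remains, put $v_S(g)=\infty$. Then
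$$
v_S(gg')=v_S(g)+v_S(g'),\qquad v_S(g+g')\ge\min\{v_S(g),v_S(g')\},
$$
with equality in the second relation when $v_S(g)\ne v_S(g')$. Also, $v_S(g)=0$ if and only if $g(a)\neq0$. The set of nonzero coordinates of an exponent vector $\alpha$ is denoted by $\operatorname{supp}\alpha$.

The first auxiliary result says that when a least monomial involves many variables, any large enough set of them carries a test that vanishes to a lower order.

**Proposition 2.2.** *For every $d$ there is an integer $c(d)>d$, depending only on $d$ and $r$, with the following property. Let $A(a)$ be invertible, let $g\in\mathcal P_d$ and $S\subseteq[m]$, and suppose that $\alpha=v_S(g)\ne\infty$. Let $K\subseteq\operatorname{supp}\alpha$ have $c(d)$ elements. Then some test $h$ of complexity at most $c(d)$, lying in $K$, satisfies*
$$
h(a)=0\qquad\text{and}\qquad v_S(h)<\alpha .
$$

*Proof.* Choose $k$ so large that
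$$
2^k-1>N:=\binom{k+r^2k^2+d}{d}.
$$
We will have $c(d)\ge k$. Let $J$ be a $k$-element subset of $K$.

Let $t$ be a vector with new indeterminates $t_e$ in the positions $e\in J$ and zeros elsewhere. Then $A(x+t)=A(x)+U_JTV_J$. Here $T$ is block diagonal with blocks $t_eI_r$, while $U_J$ and $V_J$ are the block row and block column formed by the $U_e$ and the $V_e$, $e\in J$. Expanding the inverse as a geometric series gives the Woodbury formula
$$
A(x+t)^{-1}=A(x)^{-1}-A(x)^{-1}U_J\,W\,V_JA(x)^{-1}, \tag{2.2}
$$
where
$$
W=T-TB_JT+TB_JTB_JT-\cdots,\qquad B_J=B_J(x).
$$
This resembles condensation: the dependence on $t$ passes through the two-point array $B_J$ alone.

Let $w_1,\dots,w_N$ be the monomials of degree at most $d$ in the $t_e$ and the entries of $W$. By (2.2),
$$
g(a+y+t)=\sum_{i=1}^N o_i(y)\,w_i
$$
for some $o_i\in F[[y]]$. Write $D^\beta g\in F[[y]]$ for the coefficient of $t^\beta$ on the left. Then
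$$
D^\beta g=\sum_{i=1}^N o_i\,\varphi_{i\beta}(B_J), \tag{2.3}
$$
where the polynomials $\varphi_{i\beta}\in R_k$ depend only on $r,d,k,i$ and $\beta\in\mathbb N^k$.

We use only the vectors $\beta$ that agree with $\alpha$ on a nonempty subset of $J$ and are zero elsewhere. There are $2^k-1$ of them, because $J\subseteq\operatorname{supp}\alpha$. We have
$$
D^\beta y^\gamma=\prod_e\binom{\gamma_e}{\beta_e}\,y^{\gamma-\beta},
$$
and for $\gamma=\alpha$ the product of binomial coefficients is $1$. Since $J\subseteq S$, it follows in every characteristic that
$$
v_S(D^\beta g)=\alpha-\beta<\alpha. \tag{2.4}
$$

Consider the $N\times(2^k-1)$ matrix $\Phi=(\varphi_{i\beta})$ over $R_k$. Let $\rho$ be its rank at $b=B_J(a)$. Choose $\rho$ rows, and columns $\beta_1,\dots,\beta_\rho$, whose minor is nonzero at $b$. As $\rho\le N<2^k-1$, we can choose one more column $\beta_0$.

For each $i$, let $h_i$ be the determinant formed from the chosen rows followed by row $i$, and the columns $\beta_0,\dots,\beta_\rho$. Then $h_i(b)=0$. Expansion along the last row gives
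$$
h_i=\sum_{j=0}^\rho\lambda_j\,\varphi_{i\beta_j}.
$$
The $\lambda_j$ are signed $\rho\times\rho$ minors of $\Phi$ that do not depend on $i$, and $\lambda_0(b)\neq0$. (If $\rho=0$, then $\lambda_0=1$.) Evaluate these polynomials at $B_J(a+y)$ and use (2.3) to obtain
$$
\sum_{j:\,\lambda_j(b)\neq0}\lambda_j\,D^{\beta_j}g
=\sum_{i=1}^N o_i\,h_i-\sum_{j:\,\lambda_j(b)=0}\lambda_j\,D^{\beta_j}g. \tag{2.5}
$$

The sum on the left is nonempty. By (2.4), the values of $v_S$ on its terms are distinct and smaller than $\alpha$. So $v_S$ of the left side is smaller than $\alpha$. The same must hold for some term on the right, and hence for one of the $h_i$ or one of the $\lambda_j$ with $\lambda_j(b)=0$. This is the required test.

It remains to bound its complexity. Since $\det A(a)\ne0$, we have $\alpha=v_S(g\cdot(\det A)^d)$. By (2.1), every coordinate of $\alpha$ is at most $d(r+1)$. Thus, for given $r$ and $d$, only finitely many matrices $\Phi$ can arise. Take $c(d)$ larger than $d$, $k$, and the degrees and absolute values of the coefficients of all their minors. $\square$

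The test supplied by Proposition 2.2 may be more complex than $g$. The second auxiliary result prevents the complexity from growing indefinitely.

Fix positive integers $c_1<c_2<\cdots$ and an array $b$. Call a set $K$ of $c_{j+1}$ indices *$j$-settled* if the following holds. For every test $h$ of complexity at most $c_{j+1}$ that lies in $K$ and vanishes on $b$, there is an identity
$$
u\,h=\sum_i q_i\,h_i \tag{2.6}
$$
of integer polynomials in the entries of an array on $K$. Here $u(b_K)\neq0$, and each $h_i$ is a test of complexity at most $c_j$ that lies in $K$ and vanishes on $b$. This property depends only on $b_K$.

**Lemma 2.3.** *There are integers $s$ and $\ell$, depending only on $r$ and the sequence $(c_j)$, such that every array on $s$ indices, over any field, has a $j$-settled set for some $j\in[\ell]$.*

The use of increasing maps and well-quasi-orders in the proof comes from the theory of ideals that are finitely generated up to symmetry; see [15]. Such finite generation fails in general for variables with two moving indices. The factor $u$ in (2.6) is what makes it available here.

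*Proof.* Let $R=\bigcup_kR_k$. A strictly increasing map $\sigma$ of the positive integers acts on $R$ by $\sigma X_{ij}^{pq}=X_{\sigma(i)\sigma(j)}^{pq}$. Call a prime ideal $I\subset R$ *invariant* if $h\in I\Leftrightarrow\sigma h\in I$ for all $h$ and $\sigma$. We first prove the following statement.

$(*)$ *Every invariant prime ideal $I$ has a finite subset $H$ with this property: for all $k$ and all $h\in I\cap R_k$, there is $u\in R_k\setminus I$ such that $uh$ lies in the ideal of $R_k$ generated by those translates $\sigma h'$, $h'\in H$, that belong to $R_k$.*

The *kind* of the variable $X_{ij}^{pq}$ is the triple $(p,q,\operatorname{sign}(j-i))$. Order the variables first by $\max(i,j)$, then by $\min(i,j)$, and then by kind. Every $\sigma$ preserves this order, and the variables of $R_k$ form an initial segment.

Work in the fraction field of $R/I$. Let $\delta(X)$ be the degree of the image of a variable $X$ over the subfield generated by the images of the earlier variables. Call $X$ *algebraic* if $\delta(X)<\infty$. In that case, clearing denominators in the minimal polynomial gives a *defining polynomial* of $X$. By this we mean an element of $I$ that involves only $X$ and earlier variables, has degree $\delta(X)$ in $X$, and has its leading coefficient outside $I$.

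Give an algebraic variable $X=X_{ij}^{pq}$ the label
$$
\bigl(\min(i,j),\ |i-j|,\ \delta(X)\bigr)\in\mathbb N^3 .
$$
Suppose that $X$ and $X'$ are algebraic of the same kind, and that the label of $X$ is at most that of $X'$ in each coordinate. The first two coordinates give $X'=\sigma X$ for some $\sigma$. Let $h$ be a defining polynomial of $X$. By invariance, $\sigma h$ lies in $I$ and its leading coefficient in $X'$ does not. Also, $\sigma h$ involves only $X'$ and earlier variables. Hence $\delta(X')\le\delta(X)$. The third coordinate now gives equality, so $\sigma h$ is a defining polynomial of $X'$.

By Dickson's lemma, a subset of $\mathbb N^3$ has finitely many minimal elements. For each kind, take one defining polynomial for each variable with a minimal label. Let $H$ consist of these polynomials and a generator of $I\cap\mathbb Z$. Then every algebraic variable has a defining polynomial that is a translate of a member of $H$. If the variable belongs to $R_k$, so does this polynomial.

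We verify $(*)$ by induction on the last variable $X$ occurring in $h$. It is clear for constant $h$. If $X$ is not algebraic, then all coefficients of $h$, as a polynomial in $X$, lie in $I$. If $X$ is algebraic, multiply $h$ by a power of the leading coefficient of the defining polynomial, and divide by that polynomial. The remainder lies in $I$ and has degree less than $\delta(X)$, so all its coefficients lie in $I$. In both cases apply the induction hypothesis to the coefficients. The product of all the multipliers lies outside $I$, because $I$ is prime. This proves $(*)$.

Suppose now that the lemma is false. Then for every $\nu$ there is an array on $\nu$ indices with no $j$-settled set for any $j\le\nu$. Its subarrays have no such sets either. Enumerate $R$ as $f_1,f_2,\dots$, and choose $k_i$ with $f_i\in R_{k_i}$. By Ramsey's theorem, for every $N$ we can pass to a subarray $b^N$, reindexed by $[N]$, such that:

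- $b^N$ has no $j$-settled set for any $j\le N$;
- for each $i\le N$, the value $f_i(b^N_J)$ is zero either for all $k_i$-element sets $J\subseteq[N]$ or for none.

Let $I_N\subset R_N$ be the prime ideal of polynomials vanishing on $b^N$. By a diagonal argument, pass to a subsequence along which, for each $f\in R$, the truth value of "$f\in I_N$" is eventually constant. The polynomials that eventually belong to $I_N$ form a prime ideal $I$. It is invariant by the second property above.

Take $H$ as in $(*)$. Choose $j$ so large that all translates of members of $H$ are tests of complexity at most $c_j$, and let $K=[c_{j+1}]$. Only finitely many tests of complexity at most $c_{j+1}$ lie in $K$. For each of them that belongs to $I$, statement $(*)$ gives an identity (2.6) with $u\notin I$ and all $h_i\in I$.

These tests and identities involve finitely many polynomials. For large $N$ in the subsequence, each of these polynomials belongs to $I_N$ exactly when it belongs to $I$. So $K$ is $j$-settled for $b^N$ with $N\ge j$, a contradiction. $\square$

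*Proof of Theorem 2.1.* Put $c_0=d$ and $c_{j+1}=c(c_j)$, where $c(\cdot)$ is the function of Proposition 2.2. Let $s$ and $\ell$ be given by Lemma 2.3. Note that $s\ge c_2$. Put $c=c_\ell$, let $\tau=O(m^c)$ be the number of tests of complexity at most $c$, and fix $\Lambda\subseteq F$ with
$$
|\Lambda|=r+(\tau+1)c(r+1)+1 .
$$
Over $\mathbb Q$ take $\Lambda=\{1,\dots,|\Lambda|\}$.

The *score* of a point at which $A$ is invertible is the number of tests of complexity at most $c$ that are nonzero there. A *neighbor* of the point is obtained by replacing at most $s$ of its coordinates by elements of $\Lambda$, in such a way that $A$ stays invertible. The algorithm is as follows.

> Start at the given point. As long as some neighbor has a larger score, move to it. Output all neighbors of the final point.

There are at most $\tau$ moves, and each point has polynomially many neighbors. All coordinates come from $\Lambda$ or from the initial point. So the running time is polynomial.

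Let $a$ be the final point, and take all expansions at $a$. We will use the following observation.

$(**)$ *If $g\in\mathcal P_c$, $|S|\le s$ and $v_S(g)\ne\infty$, then $g$ is nonzero at some neighbor of $a$ at which all tests counted in the score of $a$ are still nonzero.*

Indeed, multiply $g$ and each of these tests by $(\det A)^c$, and form the product of the resulting polynomials and $\det A$. Set $x_e=a_e$ for $e\notin S$. Every factor remains nonzero. By (2.1), the product has degree less than $|\Lambda|$ in each variable. It is therefore nonzero somewhere on $\Lambda^S$, which proves $(**)$.

Let $g_0\in\mathcal P_d$ be nonzero, and put $S_0=\operatorname{supp}v_{[m]}(g_0)$. Then $v_{S_0}(g_0)=v_{[m]}(g_0)$. By $(**)$ it suffices to prove that $|S_0|\le s$. Suppose that $|S_0|>s$.

For $j=1,\dots,\ell$ in turn, consider the tests of complexity at most $c_j$ that vanish at $a$. Let $g_j$ be one that minimizes $v_{S_{j-1}}$, and put
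$$
\alpha_j=v_{S_{j-1}}(g_j),\qquad S_j=\operatorname{supp}\alpha_j\subseteq S_{j-1}.
$$
Each $\alpha_j$ is finite. For $j=1$ this follows from Proposition 2.2 applied to $g_0$ and $S_0$. For $j>1$, the test $g_{j-1}$ is a candidate, and $v_{S_{j-1}}(g_{j-1})=\alpha_{j-1}$.

The test $g_\ell$ vanishes at $a$, and $v_{S_\ell}(g_\ell)\ne\infty$. If $|S_\ell|\le s$, then $(**)$ would give a neighbor of $a$ with a larger score. Hence $|S_\ell|>s$. Apply Lemma 2.3 to the array $B(a)$ on $s$ elements of $S_\ell$. We obtain $j\in[\ell]$ and a $j$-settled set
$$
K\subseteq S_\ell\subseteq S_j=\operatorname{supp}\alpha_j,\qquad |K|=c_{j+1}=c(c_j).
$$

Now apply Proposition 2.2 to $g_j\in\mathcal P_{c_j}$, with $S=S_{j-1}$. It gives a test $h$ of complexity at most $c_{j+1}$ that lies in $K$, vanishes at $a$, and has $v_S(h)<\alpha_j$.

Since $K$ is $j$-settled, $h$ satisfies an identity (2.6). Substitute $B_K(a+y)$ into it. We have $v_S(u)=0$, and $v_S(h_i)\ge\alpha_j$ for all $i$ by the choice of $g_j$. Therefore $v_S(h)\ge\alpha_j$, a contradiction. $\square$

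**Remark 1.** The proof of Lemma 2.3 gives no numerical bound on $s$ and $\ell$, but valid values can be computed from $r$ and $d$. A list of identities (2.6) certifies that $K$ is $j$-settled for all arrays satisfying a finite system of polynomial equations and inequations. By the compactness theorem, for valid $s$ and $\ell$ finitely many such certificates cover all arrays on $s$ indices. Whether a given finite collection does so is a sentence in the theory of algebraically closed fields, which is decidable. So an exhaustive search terminates.

## 3. Edmonds' problem and generic rigidity

We can now solve the problem stated in the Introduction.

**Theorem 3.1.** *For every fixed $r$ there is a deterministic polynomial-time algorithm that computes the rank of a matrix (1.1) satisfying (1.2). It also finds a point at which this rank is attained, with coordinates in an extension of $F$ if $F$ is a small finite field.*

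*Proof.* If all $L_e$, $e\ge0$, are zero, the rank is $0$. Otherwise some entry of $L(x)$ is nonzero at the origin or at a unit vector.

Starting from this entry, we maintain a point $a$ and a square submatrix $A(x)=L(x)_{P,Q}$ that is invertible at $a$. The coefficient of each variable in $A$ has rank at most $r$. For a row $i\notin P$ and a column $j\notin Q$, put
$$
g_{ij}=L(x)_{ij}-L(x)_{i,Q}\,A(x)^{-1}L(x)_{P,j}\ \in\ \mathcal P_3 .
$$
These are the entries of the Schur complement of $A$. Thus
$$
\operatorname{rank}L(x)=|P|+\operatorname{rank}(g_{ij}),\qquad
\det L(x)_{P\cup\{i\},\,Q\cup\{j\}}=\pm g_{ij}\det A. \tag{3.1}
$$

Apply Theorem 2.1 with $d=3$, and evaluate all $g_{ij}$ on the resulting list. If all values are zero, then all $g_{ij}$ vanish identically. By (3.1) the rank is then $|P|$, and it is attained at $a$. Otherwise (3.1) gives a larger submatrix and a point of the list at which it is invertible, and we repeat.

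The number of rounds is at most the number of rows of $L$. The same set $\Lambda$ serves in every round, so the coordinates do not grow. $\square$

In particular, for every fixed $k$ one can decide in deterministic polynomial time whether a determinant in which each variable occurs in at most $k$ entries is identically zero. The theorem also covers maximum rank symmetric completion of partial symmetric matrices over $\mathbb Q$, and the partitioned matrices of [16] with blocks of any fixed size.

We turn to rigidity. Give each vertex $v$ of a graph $G=(V,E)$ a vector $x_v$ of $D$ indeterminates. The *rigidity matrix* has a row for each edge and $D$ columns for each vertex. The row of $uv$ contains $x_u-x_v$ in the columns of $u$, $x_v-x_u$ in the columns of $v$, and zeros elsewhere. A graph with $|V|\ge D+1$ is generically rigid in $\mathbb R^D$ exactly when this matrix has rank $D|V|-\binom{D+1}2$; see [3].

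Computing this rank deterministically in polynomial time is a classical problem for $D\ge3$. Jackson and Jordán [21] solved it for connected graphs of maximum degree at most $D+2$ and minimum degree at most $D+1$.

**Corollary 3.2.** *For all fixed $D$ and $k$, the rank of the $D$-dimensional rigidity matrix of a graph of maximum degree at most $k$ can be computed in deterministic polynomial time. In particular, generic rigidity of such graphs can be decided in polynomial time.*

*Proof.* A coordinate of $x_v$ occurs only in the rows of the edges at $v$, so its coefficient matrix has rank at most $k$. Apply Theorem 3.1 over $\mathbb Q$. $\square$

Our method does not settle the rigidity problem for graphs of unbounded degree.

## 4. Birkhoff–von Neumann graphs

A graph with a perfect matching is *Birkhoff–von Neumann* if its perfect matching polytope consists of all nonnegative edge weightings that have sum $1$ at each vertex. Bipartite graphs and $K_4$ have this property, and the triangular prism does not.

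An *odd conformal bicycle* is a pair of vertex-disjoint odd cycles such that deleting their vertices leaves a graph with a perfect matching. By a theorem of Balas [4] (see [8, Theorem 1.5]), a graph with a perfect matching is Birkhoff–von Neumann if and only if it has no odd conformal bicycle. So recognition is in co-NP. Carvalho, Kothari, Wang and Lin [8, Problem 1.2] ask whether it is in NP, and whether it is in P. The planar case is due to Carvalho, Lucchesi and Murty; see [8, Section 2.2].

**Theorem 4.1.** *Birkhoff–von Neumann graphs can be recognized in deterministic polynomial time.*

Parallel edges do not affect the existence of an odd conformal bicycle. So let $G$ be a simple graph with a perfect matching, and give each edge $e$ an indeterminate weight $x_e$. Write $M(S)=\mathrm M(G\setminus S)\in\mathbb Z[x]$ and $M=M(\emptyset)$. Let $X$ be the symmetric weighted adjacency matrix, with $x_{uv}=0$ when $uv$ is not an edge. Modulo $2$ the matrix $X$ is alternating with Pfaffian $M$, so $\det X\equiv M^2\not\equiv0$.

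For vertex-disjoint edges $e=u_1u_2$ and $f=u_3u_4$, abbreviate $M(\{u_1,u_2\})$ to $M_{12}$, and similarly for other subsets. Put
$$
\Delta_{ef}=M\,M_{1234}+M_{12}M_{34}-M_{13}M_{24}-M_{14}M_{23}. \tag{4.1}
$$
These are the four products of Kuo's identity, with different signs. Let $\Delta^\circ_{ef}$ be the result of setting $x_e=x_f=0$ in $\Delta_{ef}$, and define
$$
Z=\frac12\sum_{\{e,f\}}x_ex_f\,\Delta^\circ_{ef}, \tag{4.2}
$$
where the sum is over unordered pairs of vertex-disjoint edges.

**Proposition 4.2.** *The polynomial $Z$ has integer coefficients. It is nonzero modulo $2$ if and only if $G$ has an odd conformal bicycle.*

**Proposition 4.3.** *Modulo $2$, the function $Z/M^2$ is a polynomial of degree at most $8$ in the $x_e$ and the entries of $X^{-1}$. Such an expression can be written down in polynomial time.*

*Proof of Theorem 4.1.* Work in characteristic $2$ with $A=X$. The coefficient of each variable has rank $2$. Find a perfect matching of $G$. At its incidence vector $X$ is a permutation matrix, and hence invertible.

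Apply Theorem 2.1 with $r=2$ and $d=8$, and evaluate the expression from Proposition 4.3 on the resulting list. All values are zero exactly when $Z\equiv0\pmod 2$. By Proposition 4.2 and Balas' theorem, this happens exactly when $G$ is Birkhoff–von Neumann. $\square$

*Proof of Proposition 4.2.* Each product in (4.1) has the form $M(S)M(\bar S)$, where $\bar S$ is the complement of $S$ in $\{u_1,\dots,u_4\}$. In our abbreviated notation, $S$ is one of $\emptyset,12,13,14$.

Superimpose a perfect matching of $G\setminus S$ and one of $G\setminus\bar S$. The result is a spanning multigraph $\omega$ whose components are doubled edges, even cycles, and two paths that pair up the $u_i$. The lengths of the two paths have the same parity, since $G$ has an even number of vertices.

Conversely, let $\omega$ be of this form, with $\gamma(\omega)$ cycles other than doubled edges. The set $S$ determines which matching contains the edge of $\omega$ at each $u_i$, and the matchings alternate along the paths. So $\omega$ arises from $M(S)M(\bar S)$ exactly when each path of odd length has zero or two ends in $S$, and each path of even length has one end in $S$. It then arises in $2^{\gamma(\omega)}$ ways. The possibilities are as follows.

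| Pairing | Path lengths | Admissible $S$ | Sum of signs in (4.1) |
|---|---|---|---|
| $12,\ 34$ | odd | $\emptyset,\ 12$ | $2$ |
| $12,\ 34$ | even | $13,\ 14$ | $-2$ |
| $13,\ 24$ | odd | $\emptyset,\ 13$ | $0$ |
| $13,\ 24$ | even | $12,\ 14$ | $0$ |
| $14,\ 23$ | odd | $\emptyset,\ 14$ | $0$ |
| $14,\ 23$ | even | $12,\ 13$ | $0$ |

Thus $\Delta^\circ_{ef}/2$ has integer coefficients. Modulo $2$, it is the sum of the weights of those $\omega$ that avoid $e$ and $f$, have $\gamma(\omega)=0$, and join $u_1$ to $u_2$ and $u_3$ to $u_4$.

Adding $e$ and $f$ to such an $\omega$ produces two disjoint cycles $C_1,C_2$ and a doubled perfect matching of the remaining vertices. Each configuration of this kind is obtained in (4.2) once for every choice of an edge of $C_1$ and an edge of $C_2$. Distinct configurations give distinct monomials. The coefficient of such a monomial in $Z$ is therefore $|C_1|\,|C_2|$ modulo $2$, which is nonzero exactly when both cycles are odd. $\square$

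For the second proposition we need (1.3) modulo $2$, where it holds for all graphs, together with its error term modulo $4$. Computing permanents and hafnians modulo powers of $2$ is due to Valiant [27], Björklund and Husfeldt [5], and Hirai and Namba [17]. It has given randomized algorithms for disjoint paths [5, 17] and shortest even cycles [6]. See also the randomized recognition of Pfaffian graphs by Pant and Singh [25]. The factor $2$ in (4.3) below is the one these computations exploit.

*Proof of Proposition 4.3.* Work in the ring of fractions $p/q$ with $p,q\in\mathbb Z[x]$ and $q\not\equiv0\pmod2$. Over this ring both $M$ and $X$ are invertible. Put $Y=X^{-1}$ and $\mu(S)=M(S)/M$.

For a set $T$ of vertices of odd size, define vectors $\xi_T$ and $\eta_T$ indexed by the vertices. Both are zero on $T$, and for $v\notin T$,
$$
\xi_T(v)=\mu(T\cup\{v\}),\qquad
\eta_T(v)=\sum_{\{w,w'\}}x_{vw}x_{vw'}\,\mu(T\cup\{v,w,w'\}).
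$$
The sum is over unordered pairs of distinct vertices outside $T\cup\{v\}$. Writing $\mathbf 1_v$ for the unit vector at $v$, we claim that
$$
X\xi_T=\sum_{v\in T}\mu(T\setminus\{v\})\,\mathbf 1_v+2\eta_T . \tag{4.3}
$$
The entry of the left side at $v$ is $\sum_{w\notin T}x_{vw}\,\mu(T\cup\{w\})$. If $v\in T$, this is the expansion of $\mu(T\setminus\{v\})$ according to the edge that covers $v$. If $v\notin T$, expand each $\mu(T\cup\{w\})$ according to the edge $vw'$ that covers $v$. Each pair $\{w,w'\}$ then occurs twice. This proves (4.3).

Multiply (4.3) by $Y$ and reduce modulo $2$. For $w\notin T$ we get
$$
\mu(T\cup\{w\})\equiv\sum_{v\in T}Y_{wv}\,\mu(T\setminus\{v\}). \tag{4.4}
$$
In particular $\mu(\{v,w\})\equiv Y_{wv}$, so (4.4) is the recurrence of [10, Proposition 2.2] modulo $2$. By induction, for $|S|$ even, $\mu(S)$ is congruent to an explicit polynomial of degree $|S|/2$ in the entries of $Y$, namely the Pfaffian in (1.3).

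Now take $T=\{u_1,u_2,u_3\}$. Applying (4.3) to $T$ and to its three one-element subsets gives
$$
\xi_T-\sum_{v\in T}\mu(T\setminus\{v\})\,\xi_{\{v\}}
=2Y\Bigl(\eta_T-\sum_{v\in T}\mu(T\setminus\{v\})\,\eta_{\{v\}}\Bigr).
$$
Denote the entry of the right side at $u_4$ by $2\theta_{ef}$. Then
$$
\mu_{1234}-\mu_{12}\mu_{34}-\mu_{13}\mu_{24}-\mu_{14}\mu_{23}=2\theta_{ef}. \tag{4.5}
$$
By (4.4) and the definition of the vectors $\eta$, the function $\theta_{ef}$ is congruent to an explicit polynomial of degree at most $6$ in the edge variables and the entries of $Y$.

Setting $x_e=x_f=0$ replaces $M$, $M_{12}$ and $M_{34}$ by
$$
M-x_eM_{12}-x_fM_{34}+x_ex_fM_{1234},\qquad M_{12}-x_fM_{1234},\qquad M_{34}-x_eM_{1234},
$$
respectively. It leaves the other factors in (4.1) unchanged. Substituting into (4.2) and using (4.5), we obtain
$$
\frac Z{M^2}=\sum_{\{e,f\}}x_ex_f\Bigl(\theta_{ef}+(\mu_{12}-x_f\,\mu_{1234})(\mu_{34}-x_e\,\mu_{1234})\Bigr).
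$$
Modulo $2$, the right side is an explicit polynomial of degree at most $8$ with polynomially many terms. $\square$

A matching covered graph is *solid* if and only if all its bricks are Birkhoff–von Neumann, and its bricks can be computed in polynomial time; see [9] and [8, Section 2]. Theorem 4.1 therefore has the following consequence.

**Corollary 4.4.** *Solid matching covered graphs, and in particular solid bricks, can be recognized in deterministic polynomial time.* $\square$
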